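\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\Disc}{\mathscr{D}\mathrm{isc}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BTop}{\mathrm{BTop}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\bEmb}{\overline{\mathrm{Emb}}}
\newcommand{\CE}{\mathrm{CE}}
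\newcommand{\CI}{\mathrm{CI}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\oC}{\mathrm{C}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\inc}{\mathrm{inc}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{nex}{Example}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{Graph homology, disc bundles, and the Disc-structure space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every class in the homology of Kontsevich's graph complex of loop order at least three is realised by a smooth disc bundle over a sphere, in all sufficiently large dimensions of the appropriate parity, even or odd. We also compute the rational homotopy groups of all higher layers of Weiss' orthogonal tower for concordances of discs: they are given by graph homology. Both results rest on a property of Krannich and Kupers' $\Disc$-structure space, namely that its rational analogue for concordances has no Weiss derivatives of positive order. We deduce this from invariance under the tangential $2$-type, by twisting the stabilisation map with vector bundles.
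\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Smooth bundles of closed $d$-discs with trivialised boundary are classified by the space $\BDiff_\partial(D^d)$. By smoothing theory this is a component of $\Omega^d(\Top(d)/\OO(d))$, so it is also the main source of information on the group $\Top(d)$ of homeomorphisms of $\bfR^d$. Surgery and pseudoisotopy theory describe it in terms of algebraic $K$- and $L$-theory, in a range of degrees that grows linearly with $d$. Kontsevich \cite{Kontsevich} proposed that beyond this range one should meet the homology of a combinatorial chain complex.

This \emph{graph complex} $\GC_d$ is spanned over $\bfQ$ by suitably oriented connected graphs whose vertices have valence at least three. A graph with $v$ vertices and $a$ edges has degree $a(d-1)-(v-1)d$, and the differential splits vertices. The complex is a sum of finite-dimensional subcomplexes $\GC_d^k$ indexed by the \emph{loop order} $k=a-v+1\ge2$, and up to a shift $\GC^k_d$ depends only on the parity of $d$.

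The two sides can be compared by means of the little discs operad $E_d$. The group $\Top(d)$ acts on $E_d$ \cite{BdBWConf}, hence on its rationalisation $E_d^\bfQ$, and Fresse--Turchin--Willwacher \cite{FTW} showed that the homotopy groups of $\Aut(E_d^\bfQ)$ in degrees above $d$ are the homology groups of $\GC_d$. As $\OO(d)$ has no rational homotopy in degrees above $2d$, we obtain for $i>d+1$ a map
\begin{equation}\label{equ:invariant}
	\pi_i(\BDiff_\partial(D^d))_\bfQ\cong\pi_{i+d}(\Top(d))_\bfQ\lra\pi_{i+d}(\Aut(E_d^\bfQ))\cong \oH_{i+d}(\GC_d).
\end{equation}
Randal-Williams \cite{RW} has suggested that this map accounts for all the rational homotopy of $\Top(d)$ that is not seen by $K$- and $L$-theory. Its failure to be an isomorphism is measured by a rational version of the \emph{$\Disc$-structure space} of Krannich and Kupers \cite{KK}. They proved that in dimensions $d\ge5$ the $\Disc$-structure space of a manifold depends only on its tangential $2$-type. The point of this work is that such an invariance property, used for all dimensions at once, is a strong constraint. We draw three conclusions:
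\begin{enumerate}[A)]
	\item all of graph homology is realised by disc bundles in high dimensions,
	\item the higher layers of the orthogonal tower for concordances are graph homology, and
	\item the $\Disc$-structure space contributes nothing to these layers, for any manifold.
\end{enumerate}

\renewcommand\thesubsection{\Alph{subsection})}
\subsection{Realisation}
The homology of $\GC_d^k$ lies in degrees close to $kd$, so for large $d$ the different loop orders occupy separate bands of degrees. Our first result is that each band is hit by \eqref{equ:invariant}.

\begin{bigthm}\label{bigthm:realisation}
For every $k\ge3$ there is a number $d_0$ such that the map
\[\pi_i(\BDiff_\partial(D^d))_\bfQ\lra \oH_{i+d}(\GC^k_d)\]
induced by \eqref{equ:invariant} is surjective for all $d\ge d_0$ and all $i$.
\end{bigthm}

\begin{nex}
For $d=2n+1$ there are classes of loop orders $6$ and $7$ in degrees $12n-6$ and $14n-8$ (see \cite[Section 8.2]{KK}). They are not supported on trivalent graphs. So for large $n$, the space $\BDiff_\partial(D^{2n+1})$ has nontrivial rational homotopy groups in the odd degrees $10n-7$ and $12n-9$. For even $d$, the group $\oH_{k(d-2)}(\GC^k_d)$ is the weight $k$ part of the Grothendieck--Teichm\"uller Lie algebra \cite{Willwacher}, so for large $d$ this is a quotient of $\pi_{k(d-2)-d}(\BDiff_\partial(D^d))_\bfQ$.
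\end{nex}

\subsection{The orthogonal tower}
Write $\oC(N)$ for the space of concordances of a compact manifold $N$, and $D^V$ for the unit disc in a Euclidean space $V$. Stabilisation makes $V\mapsto \oC(D^V)$ a functor in the sense of Weiss' orthogonal calculus \cite{WeissOrthogonal}. The bottom stage of its Taylor tower is the stable concordance space, which is the subject of Waldhausen's theory. The $j$th layer is the infinite loop space of $(S^{jV}\wedge\Theta^{(j)})_{h\OO(j)}$ for an $\OO(j)$-spectrum $\Theta^{(j)}$, the \emph{$j$th derivative}. The rational case $j=1$ is understood by work of Krannich and Randal-Williams \cite{KrRW}. We compute all the remaining layers.

\begin{bigthm}\label{bigthm:tower}
For $j\ge2$, the $j$th derivative $\Theta^{(j)}$ of $V\mapsto\oC(D^V)$ satisfies
\[\pi_i\big((S^{jd}\wedge\Theta^{(j)})_{h\OO(j)}\big)_\bfQ\cong \oH_{i+d+1}(\GC_d^{j+1})\oplus\oH_{i+d+2}(\GC_{d+1}^{j+1})\]
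for all $d\ge0$ and all $i$.
\end{bigthm}

Smoothing theory expresses $\oC(D^d)$ in terms of $\Top(d+1)/\Top(d)$, so this confirms the prediction of \cite{RW} at the level of orthogonal calculus, for both parities and all loop orders.

\subsection{Linearity of the $\Disc$-structure space}
Embedding calculus approximates $\oC(N)$ by a tower built from configuration spaces of $N$. We write $T_\infty^\bfQ\oC(N)$ for the limit of the rationalised tower. The fibre of $\oC(N)_\bfQ\to T^\bfQ_\infty\oC(N)$ is the rational analogue for concordances of the looped $\Disc$-structure space. In Section~\ref{sec:linearity} we make it natural with respect to stabilisation, and prove:

\begin{bigthm}\label{bigthm:linearity}
Let $M$ be a compact smooth manifold, $j\ge1$, and $m>8j$. Then the map
\[\oC(M\times D^m\times D^V)_\bfQ\lra T_\infty^\bfQ\oC(M\times D^m\times D^V)\]
of functors in $V$ induces an equivalence on $j$th derivatives.
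\end{bigthm}

The factor $D^m$ is harmless: it shifts the functor $V\mapsto \oC(M\times D^V)$ and so suspends its derivatives. There is no condition on the fundamental group of $M$. Thus embedding calculus, which does not converge in codimension zero, nevertheless computes every rational derivative of positive order.

\begin{nrem}
We do not prove that \eqref{equ:invariant} is injective modulo $K$- and $L$-theory, and we give no bound for $d_0$. Theorem~\ref{bigthm:tower} would yield upper bounds for the homotopy groups of an individual disc if the rational orthogonal tower converges. We neither prove nor use this.
\end{nrem}

\renewcommand\thesubsection{\thesection.\arabic{subsection}}
\setcounter{subsection}{0}
\subsection{Relation to earlier work}
Watanabe used clasper surgery to realise the top-valence part of the theory, that is, the classes given by trivalent graphs, first for odd-dimensional discs \cite{WatanabeII} and then for even-dimensional ones \cite{WatanabeEven}. Botvinnik and Watanabe \cite{BW} have extended this construction to a chain map defined on the graph complex, for discs of large even dimension. These works detect bundles by configuration space integrals, which we do not use.

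Kupers--Randal-Williams \cite{KuRW} and Krannich--Randal-Williams \cite{KrRW} computed the first bands of $\pi_*(\BDiff_\partial(D^d))_\bfQ$ from the stable homology of moduli spaces of manifolds. We use no such theorem, and this is why the parity of $d$ plays no role in our argument.

The invariance result in Section~\ref{sec:invariance} is a variant of the main step in the proof of \cite[Theorem A]{KK}. The comparison of configuration spaces in different dimensions by inverting an Euler class in Section~\ref{sec:localisation} is modelled on Allday's localisation theorem for rational homotopy groups \cite{Allday} and on the study of the $\OO(d)$-action on $E_d$ by Khoroshkin and Willwacher \cite{KW}.

\subsection{Summary of proofs}
A concordance of a manifold $P$ can be stabilised along any vector bundle $\xi$ over $P$, which gives a concordance of the disc bundle of $\xi$. Take for $P$ a thickening of a $2$-connected complex $K$. The $\Disc$-structure space cannot tell $P$ from a small disc in it, wherever that disc is placed. So on $\Disc$-structure spaces, the family of stabilisation maps along the fibres of $\xi$ is constant over $K$. On a $j$th derivative, however, this family is the $j$th power of the Euler class of $\xi$. If that power is nonzero then the derivative must vanish. This proves Theorem~\ref{bigthm:linearity} (Section~\ref{sec:linearity}).

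In Section~\ref{sec:euler} we examine the same family on the graph homology side. The coefficient of the $j$th power of the Euler class defines an operator $\kappa$ from classes of loop order $j+1$ in dimension $d$ to such classes in a larger dimension. We prove that $\kappa$ is bijective, by restricting concordances to the zero section and applying a localisation theorem.

The two remaining theorems follow. Constancy of the family implies that the obstruction to realising a class vanishes on the image of $\kappa$, which gives Theorem~\ref{bigthm:realisation} (Section~\ref{sec:realisation}). Bijectivity of $\kappa$ also forces the Taylor tower of $T_\infty^\bfQ\oC(D^V)$ to be the filtration by bands, which gives Theorem~\ref{bigthm:tower} (Section~\ref{sec:tower}).

\section{Preliminaries}
\subsection{Conventions}
Manifolds are smooth, and corners are rounded when necessary. Limits, colimits and commutative diagrams are meant in the $\infty$-categorical sense. Homology has rational coefficients. We identify rational spectra with rational chain complexes.

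For a pointed space $Y$, let $\lambda Y$ be the suspension of the chain complex underlying Quillen's Lie model of the $1$-connected cover of $Y$. So $\pi_i\lambda Y=\pi_i(Y)_\bfQ$ for $i\ge2$. This is the form of rationalisation that we use throughout. The functor $\lambda$ preserves filtered colimits, and it preserves finite limits on homotopy groups of degree at least $3$. For a connected pointed space $A$, the complex $\Sigma^{-1}\lambda(\Sigma A)$ is naturally the free Lie algebra on the reduced chains of $A$.

Low degrees will not matter. We call a map an \emph{almost equivalence}, and write $\approx$, if its fibre has homotopy only in degrees $\le c_0$. Here $c_0$ is an absolute constant, which we enlarge finitely often without comment. A limit of almost equivalences is an almost equivalence.

\subsection{Concordances and their stabilisation}
The space $\oC(N)$ consists of the diffeomorphisms of $N\times I$ that fix a neighbourhood of $N\times0\cup\partial N\times I$. For a submanifold $A\subset N$, the space $\CE(A,N)$ of \emph{concordance embeddings} consists of the embeddings $A\times I\hookrightarrow N\times I$ that are standard near $A\times 0\cup(A\cap\partial N)\times I$ and send $A\times1$ to $N\times1$.

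We need a model for stabilisation that is functorial in vector bundles, and use one familiar from the theory of generating functions (cf.\ \cite{EG}). Let $\cM_m$ be the $\infty$-category of pairs $(P,\xi)$ of a compact $m$-manifold and a Euclidean vector bundle over it. Its morphisms are embeddings of the interiors, covered by isometric injections of bundles. Let $\cF(P,\xi)$ be the space of smooth functions $\epsilon(v,t)$ on $\xi\times\bfR$ such that
\begin{enumerate}
	\item $\epsilon$ is supported over a compact subset of $\mathrm{int}(P)\times\bfR$,
	\item $\epsilon$ and its derivative along the fibres of $\xi$ are bounded, and
	\item the function $t+|v|^2+\epsilon(v,t)$ has no critical points.
\end{enumerate}
In a compact family we require the supports and bounds to be uniform. Extension by zero in $P$, and precomposition with orthogonal projection in $\xi$, make $\cF$ a functor from $\cM_m$ to pointed spaces. We write $D(\xi)$ for the disc bundle of $\xi$.

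\begin{lem}\label{lem:model}\
\begin{enumerate}
	\item There is an equivalence $\cF(P,\xi)\simeq\oC(D(\xi))$, natural in embeddings of $P$ and isomorphisms of $\xi$.
	\item\label{enum:axis} For a Euclidean space $W$, the composition of stabilisation and restriction
	\[\oC(D(\xi))\lra\oC(D(\xi)\times D^W)\lra\CE(D(\xi),D(\xi)\times D^W)\]
	is the map induced by the inclusion $D(\xi)\subset D(\xi)\times D^W$. This holds $\OO(W)$-equivariantly and naturally in embeddings of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiply $\epsilon$ by a cut-off function $\chi(|v|/R)$. For large $R$ this creates no critical points, since the fibre derivative of $|v|^2$ dominates where $|v|\ge R$. So $\cF(P,\xi)$ is equivalent to its subspace of compactly supported functions. In the coordinates $(v,t+|v|^2)$ this subspace is Cerf's space of functions without critical points \cite{Cerf}. It is equivalent to $\oC(D(\xi))$ by integrating a gradient-like vector field, and such fields form a convex set.

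Near $\xi\times\bfR\subset(\xi\oplus W)\times\bfR$, the stabilised and cut-off function is the old function plus $|w|^2$. There we can use the old gradient-like field, with zero component in the $W$-direction. The resulting concordance restricts to the old one on $D(\xi)\times I$. These choices are contractible, equivariant, and preserve supports in $P$.
\end{proof}

The same change of coordinates gives $\cF(D^m,V)\simeq\cF(*,\bfR^m\oplus V)$, naturally in $V$. The functor $V\mapsto\oC(D^V)$ of the introduction is $\cF(*,V)$.

\subsection{Embedding calculus}
For a compact manifold $A$, let $\cO_n(A)$ be the poset of open subsets that are a disjoint union of a collar of $\partial A$ and at most $n\le\infty$ discs (finitely many if $n=\infty$). Subsets of $A$ are always understood together with a collar. Let $F$ be a contravariant functor on open subsets of $A$ that is good in the sense of \cite{WeissImmersion}. Then $T_nF(O)$ is the limit of $F$ over those $U\in\cO_n(A)$ that lie in $O$. We use the following facts.
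\begin{enumerate}[label=(E\arabic*),ref=(E\arabic*)]
	\item\label{enum:descent} $T_nF$ satisfies descent for complete Weiss $n$-covers \cite{BdBWSheaf}. These are families of open subsets such that every set of at most $n$ points lies in a member, and each finite intersection of members is covered in this sense by members.
	\item\label{enum:layers} The fibre of $T_sF(A)\to T_{s-1}F(A)$ is a space of compactly supported sections over the space of unordered configurations of $s$ points in the interior of $A$. The fibre over a configuration is the total fibre of the cube of values of $F$ on neighbourhoods of its subsets \cite[Sections 9, 10]{WeissImmersion}.
	\item\label{enum:convergence} Let $F$ be the functor of embeddings or concordance embeddings into a manifold $N$. If $O$ is built from a collar by finitely many handles whose cores have codimension $\ge3$ in $N$, then the connectivity of $F(O)\to T_nF(O)$ tends to infinity with $n$. The same holds for $O\mapsto F(D(\xi)|_O)$, with the cores thickened by the fibres of $D(\xi)$. This follows from the multiple disjunction theorems \cite{Goodwillie,GK} by \cite[Section 2]{GW}.
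\end{enumerate}
On a finite handlebody, $T_n$ for finite $n$ is an iterated finite limit. So $\lambda T_nF\approx T_n\lambda F$, and in the situation of \ref{enum:convergence} we get $\lambda F(O)\approx T_\infty\lambda F(O)$. We set
\[T_\infty^\bfQ\oC(N)\coloneqq T_\infty\lambda\CE(-,N)(N).\]

\subsection{Orthogonal calculus}
A functor $F$ from Euclidean spaces and isometric injections to rational spectra has Taylor approximations $\cP_jF$, layers $\cL_jF$, and derivatives $F^{(j)}$ with $F^{(0)}=F$. The following is from \cite{WeissOrthogonal}.
\begin{enumerate}[label=(O\arabic*),ref=(O\arabic*)]
	\item\label{enum:o-fibre} There are fibre sequences $F^{(j+1)}(V)\to F^{(j)}(V)\to\Omega^jF^{(j)}(V\oplus\bfR)$, natural in $V$.
	\item\label{enum:o-euler} The map $F^{(j)}(V)\to F^{(j)}(V\oplus W)$ extends $\OO(W)$-equivariantly along $S^0\subset S^{jW}$ to a map $S^{jW}\wedge F^{(j)}(V)\to F^{(j)}(V\oplus W)$.
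	\item\label{enum:o-theta} The spectrum $\Theta^{(j)}F=\colim_V\Omega^{jV}F^{(j)}(V)$ satisfies $\cL_jF(V)\simeq(S^{jV}\wedge\Theta^{(j)}F)_{h\OO(j)}$.
	\item\label{enum:o-conn} If $F^{(j+1)}(V)$ is $((j+1)\dim V-c)$-connected for all large $V$, then so is the fibre of $F(V)\to\cP_jF(V)$, possibly for another constant $c$.
\end{enumerate}
We note some consequences of \ref{enum:o-theta}. For $j\ge1$, the functor $\Theta^{(j)}$ inverts almost equivalences and commutes with rationalisation. We have $\Theta^{(j)}(F(W\oplus-))\simeq S^{jW}\wedge\Theta^{(j)}F$, and the map to this spectrum from $\Theta^{(j)}F$ is induced by $S^0\subset S^{jW}$. Finally, the Thom isomorphism gives
\begin{equation}\label{equ:periodicity}
	\pi_i\cL_jF(V)\cong\pi_{i+2j}\cL_jF(V\oplus\bfR^2).
\end{equation}

\subsection{The $E_d$-operad and graph homology}
Let $d\ge5$. Write $\bEmb_\partial$ for embeddings modulo immersions relative to the boundary, and $\Map_{\le n}$ for derived maps of operads truncated at arity $n$. Set
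\[X_{d,n}\coloneqq T_n\lambda\bEmb_\partial(-,D^d)(D^d),\qquad X_d\coloneqq X_{d,\infty}.\]
By \cite{BdBWConf,DT} there are equivalences $T_n\bEmb_\partial(D^d,D^d)\simeq\Omega^{d+1}\Map_{\le n}(E_d,E_d)$, compatible in $n$. By \cite[Section 7.6]{KK}, for finite $n$ the higher homotopy groups of $\Map_{\le n}(E_d,E_d)$ are finitely generated and rationalise to those of $\Map_{\le n}(E_d,E_d^\bfQ)$. With \cite[Corollary 5]{FTW} this gives, for $i>c_0$,
\begin{equation}\label{equ:ftw}
	\pi_iX_{d,n}\cong\pi_{i+d+1}\Map_{\le n}(E_d,E_d^\bfQ)\quad\text{and}\quad\pi_iX_d\cong\oH_{i+d+1}(\GC_d).
\end{equation}
The bivalent loop graphs of \cite{FTW} have degree less than $d$, so they do not appear. The immersion term $\Omega^d\OO(d)$ has no rational homotopy above degree $d$. In these degrees, embedding calculus thus gives a map $\pi_i(\Diff_\partial(D^d))_\bfQ\to\pi_iX_d$, and this is the map \eqref{equ:invariant} \cite[Section 8.1]{KK}.

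The complex $\GC_d^k$ lies in degrees from $k(d-3)+3$ to $k(d-1)-1$, and the homology of $\GC_d^2$ is at most one-dimensional. For $k\ge3$ it is known \cite{Willwacher,BrunWillwacher} that
\begin{equation}\label{equ:range}
	\oH_q(\GC_d^k)=0\quad\text{unless}\quad k(d-3)+3\le q\le k(d-2).
\end{equation}

We need to know that the towers $\{X_{d,n}\}_n$ converge at a rate that is independent of $d$.

\begin{lem}\label{lem:uniform}
Fix $j\ge1$ and $c\ge0$, and consider degrees $i$ with $|i-jd|\le c$.
\begin{enumerate}[label=\textup{(U\arabic*)},ref=(U\arabic*)]
	\item\label{enum:u-inj} There is an $n$ such that $\pi_iX_d\to\pi_iX_{d,n}$ is injective for all large $d$.
	\item\label{enum:u-ml} For each $n$ there is an $n'\ge n$ such that, for all large $d$, the groups $\pi_iX_{d,n'}$ and $\pi_iX_d$ have the same image in $\pi_iX_{d,n}$.
\end{enumerate}
\end{lem}

\begin{proof}
The operad $E_d$ is rationally formal \cite{FW}. As in \cite{FTW} (see Section 10 there for truncations), the homotopy groups of $\Map_{\le n}(E_d,E_d^\bfQ)$ are therefore the homology of a complex of derived biderivations of the Hopf cooperad $\oH^*(E_d)$, truncated at arity $n$. Give $\oH^{w(d-1)}(E_d)$ weight $w$. The complex then splits according to the amount $k$ by which a biderivation changes weight. Shifting weight $w$ by $2w$ degrees is a symmetric monoidal autoequivalence of weight-graded complexes, and it turns $\oH^*(E_d)$ into $\oH^*(E_{d+2})$. So for $d$ of fixed parity we have, compatibly in $n$,
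\[\pi_q\Map_{\le n}(E_d,E_d^\bfQ)\cong\textstyle\bigoplus_k(A^k_n)_{q-kd}\]
for towers $\{A_n^k\}_n$ of graded vector spaces that do not depend on $d$.

The layer of arity $s\ge2$ is described in \cite[Section 7.3]{KK}. It is built from two finite type pieces. One is the cohomology of the Fulton--MacPherson space relative to its boundary, which lies in degrees $a(d-1)+s-2$ for weights $0\le a\le s-1$. The other is the homotopy of the total fibre of the cube of configuration spaces, which lies in degrees $w(d-2)+1$ for weights $w\ge s-1$. They contribute to $k=w-a\ge0$ in degree $k(d-2)+3-s-a$. Hence $A^k_n$ is finite-dimensional and lies in degrees between $-2k-2n$ and $-2k+1$. For bounded $n$ and large $d$, only $k=j+1$ therefore contributes to $\pi_iX_{d,n}$.

The same holds for $n=\infty$. Indeed, letting $d$ grow in \eqref{equ:ftw} shows that for $k\ge2$ the limit $\lim_nA_n^k$ is, up to the shift by $kd$, the homology of $\GC_d^k$. So the claim concerns the single tower $\{A_n^{j+1}\}_n$ for each parity. It holds because this is a tower of finite-dimensional vector spaces with finite-dimensional limit.
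\end{proof}

\section{Theorem~\ref{bigthm:linearity}: linearity}\label{sec:linearity}
\subsection{The rational $\Disc$-structure spectrum}
Set $\cC\coloneqq\lambda\cF$. This is a functor from $\cM_m$ to rational spectra. We call a morphism in $\cM_m$ a \emph{puncturing} if it is equivalent to one of the form $(P\setminus U,\xi)\to(P,\xi)$ with $U\in\cO_\infty(P)$. Puncturings span a full subcategory of the arrow category of $\cM_m$, with source and target functors to $\cM_m$.

\begin{dfn}
Let $\cS$ be the right Kan extension of $\cC\circ\mathrm{source}$ along the target functor. The identity morphisms are puncturings, so there is a map $\cS\to\cC$. We write $\cX$ for its cofibre, and
\[\cS\lra\cC\lra\cX\xrightarrow{\ \partial\ }\Sigma\cS\]
for the resulting sequence of functors on $\cM_m$.
\end{dfn}

\begin{lem}\label{lem:formula}
We have $\cS(P,\xi)\simeq\lim_{U\in\cO_\infty(P)}\cC(P\setminus U,\xi)$. If $m\ge3$, then
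\[\cX(P,\xi)\approx\lim_{U\in\cO_\infty(P)}\lambda\CE(D(\xi)|_U,D(\xi))\approx T_\infty^\bfQ\oC(D(\xi)).\]
\end{lem}

\begin{proof}
By definition, $\cS(P,\xi)$ is a limit over the category of morphisms $(P,\xi)\to(P',\xi')$ together with a puncturing $P'\setminus U'$ of the target. It suffices to show that the evident functor from $\cO_\infty(P)^{\mathrm{op}}$ to this category is initial. So fix such an object, and let $A'$ be the finite set of centres of the discs in $U'$. By isotopy extension, the space of lifts of $P\setminus U\to P'$ to $P'\setminus U'$ is equivalent to the fibre of
\[\Emb(A',P'\setminus(P\setminus U))\lra\Emb(A',P').\]
We must show that the colimit of these fibres over $U$ is contractible. This holds because the open sets $P'\setminus(P\setminus U)$ form a complete Weiss $\infty$-cover of $P'$, so that the colimit of the sources is the target (see \cite[Section 4.2]{KK}).

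The first almost equivalence comes from the isotopy extension fibre sequences
\[\oC(D(\xi)|_{P\setminus U})\lra\oC(D(\xi))\lra\CE(D(\xi)|_U,D(\xi))\]
and the contractibility of $\cO_\infty(P)$. For the second, note that $D(\xi)|_U$ is built from a collar of $\partial D(\xi)$ by handles whose cores have codimension $m\ge3$, and that these sets form a complete Weiss $\infty$-cover of $D(\xi)$. Now apply \ref{enum:convergence} and \ref{enum:descent}.
\end{proof}

In particular, $V\mapsto\cX(M\times D^m,V)$ is the functor meant by the target in Theorem~\ref{bigthm:linearity}.

\subsection{Invariance}\label{sec:invariance}
\begin{prop}\label{prop:invariance}
If $P'$ is obtained from $P$ by attaching handles of index $\ge3$, and $\xi$ is a bundle over $P'$, then $\cS(P,\xi|_P)\to\cS(P',\xi)$ is an almost equivalence.
\end{prop}

\begin{proof}
Consider the functor $G(O)=\cC(P'\setminus O,\xi)$ of subsets $O\subset P'$. Up to almost equivalence it is the fibre of a map from a constant functor to $\lambda\CE(D(\xi)|_O,D(\xi))$, so \ref{enum:convergence} applies to it. Let $O_0=P'\setminus P$. By Lemma~\ref{lem:formula}, the map in question is the composition
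\[\lim_{U\in\cO_\infty(P)}G(O_0\cup U)\lra\lim_{U\in\cO_\infty(P)}T_\infty G(O_0\cup U)\simeq T_\infty G(P'),\]
where the equivalence is \ref{enum:descent}. Turning the handles upside down shows that $O_0\cup U$ is built from a collar of $\partial P'$ by handles whose cores have codimension $\ge3$. So the first map is an almost equivalence by \ref{enum:convergence}.
\end{proof}

\subsection{Twisting by a vector bundle}
Let $K$ be a finite CW complex with a single $0$-cell $b_0$ and no cells of dimension $1$ or $2$, and let $\xi$ be a Euclidean vector bundle over $K$. A functor $F$ from Euclidean spaces to rational spectra gives a local system $b\mapsto F(\xi_b)$ on $K$, which receives a map from the constant system $F(0)$. We obtain maps
\[C_*(K)\otimes F(0)\xrightarrow{\ \sigma_\xi\ }\colim_{b\in K}F(\xi_b)\xleftarrow{\ \inc\ }F(\xi_{b_0}).\]
The next result is the key step of this work.

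\begin{prop}\label{prop:twisting}
Let $M$ be a compact manifold and $m>2\dim K$. Let $F$ be one of the functors
\[W\longmapsto\cS(M\times D^m,W)\qquad\text{or}\qquad W\longmapsto\Theta^{(j)}\big(\cS(M\times D^m,W\oplus-)\big)\quad\text{with }j\ge1.\]
Suppose that $y\in\pi_iF(0)$, $y'\in\pi_{i+q}F(\xi_{b_0})$ and $z\in\oH_q(K)$ with $q>0$ satisfy
\[\sigma_\xi(z\otimes y)=\inc(y').\]
In the first case assume also that $i>c_0$. Then $y'=0$.
\end{prop}

\begin{proof}
By general position there is a codimension zero handlebody $P\subset D^m$ homotopy equivalent to $K$, with one handle for each cell. Extend $\xi$ over $P$. Small round discs centred at the points of $K$ give a map $K\to\Emb(D^m,P)$. It is covered by a family of morphisms $(D^m,\xi_b)\to(P,\xi)$, and its composition with $\Emb(D^m,P)\to\Emb(D^m,D^m)$ is homotopic to the constant map at the identity.

Omitting the factor $M$ from the notation, functoriality of $\cS$ gives a commutative diagram
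\[\begin{tikzcd}
	&C_*(K)\otimes\cS(D^m,V)\arrow[dl,"\varepsilon"']\arrow[d]\arrow[r,"\sigma_\xi"]&\colim\limits_{b\in K}\cS(D^m,\xi_b\oplus V)\arrow[d]&\cS(D^m,\xi_{b_0}\oplus V)\arrow[l,"\inc"']\arrow[dl,"\approx"]\\
	\cS(D^m,V)&\cS(P,V)\arrow[l,"\approx"]\arrow[r]&\cS(P,\xi\oplus V)&
\end{tikzcd}\]
that is natural in $V$. Here $\varepsilon$ is induced by the augmentation of $C_*(K)$. The manifold $M\times P$ is obtained from $M\times D^m$ by attaching handles of index $\ge3$. So by Proposition~\ref{prop:invariance}, the right diagonal map is an almost equivalence, and so is the map $\cS(D^m,V)\to\cS(P,V)$. The lower left map is a retraction of the latter, hence also an almost equivalence.

Now set $V=0$ in the first case, and apply $\Theta^{(j)}$ in the second. As $q>0$ we have $\varepsilon(z\otimes y)=0$, so $z\otimes y$ maps to zero under the left vertical map. Hence $y'$ maps to zero under the right diagonal map, so $y'=0$.
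\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigthm:linearity}]
We must show that $\Theta\coloneqq\Theta^{(j)}\cS(M\times D^m,-)$ vanishes. Take $K=\mathbf{HP}^j$, its tautological bundle $\xi$ of rank $4$, and its fundamental class $z$. The second functor in Proposition~\ref{prop:twisting} is $F(W)=S^{jW}\wedge\Theta$, and $\sigma_\xi$ is induced by the zero section $K_+\to K^{j\xi}$ of the Thom space. Under the Thom isomorphism, the zero section sends $z$ to $e(\xi)^j\cap z$, which is the class of a point up to sign. So for every $y\in\pi_*\Theta$ we have
\[\sigma_\xi(z\otimes y)=\pm\,\inc(\Sigma^{4j}y).\]
By the proposition, $y=0$.
\end{proof}

\section{The Euler operator}\label{sec:euler}
In this section $m\ge3$ and $V$ is a Euclidean space. We set
\[d=m+\dim V,\qquad N=D^m\times D^V,\qquad\cX(V)=\cX(D^m,V).\]
The meaning of ``$d$ is large'' will not depend on how $d$ is divided between $m$ and $V$. For a Euclidean space $W$ and $1\le n\le\infty$, we set
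\[Y_n(W)\coloneqq T_n\lambda\CE(-,N\times D^W)(N).\]
Here the source stays $d$-dimensional and only the target is enlarged. By Lemma~\ref{lem:formula} we have $\cX(V)\approx Y_\infty(0)$. Restricting concordance embeddings from $U\times D^V\times D^W$ to $U\times D^V$, and using \ref{enum:descent}, defines the map $\rho$ in a square
\begin{equation}\label{equ:square}
\begin{tikzcd}
	\cX(V)\arrow[r]\arrow[d,"\sigma"']&Y_n(0)\arrow[d,"\iota"]\\
	\cX(V\oplus W)\arrow[r,"\rho"]&Y_n(W).
\end{tikzcd}
\end{equation}
The map $\sigma$ is stabilisation, and $\iota$ is induced by the inclusion $N\subset N\times D^W$. The square is defined after passing to $c_0$-connected covers. It commutes $\OO(W)$-equivariantly by Lemma~\ref{lem:model}~\ref{enum:axis}.

\subsection{Bands}
\begin{lem}\label{lem:bands}
Above degree $c_0$, the group $\pi_i\cX(V)$ vanishes unless $j(d-3)-1\le i\le jd$ for some $j\ge1$. We call this range of degrees the \emph{$j$th band}. For fixed $j$ and large $d$ the following holds.
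\begin{enumerate}
	\item\label{enum:band-1} The first band has total dimension at most $3$.
	\item\label{enum:band-j} In the $j$th band for $j\ge2$, there is a short exact sequence
	\[0\lra\oH_{i+d+2}(\GC^{j+1}_{d+1})\lra\pi_i\cX(V)\lra\oH_{i+d+1}(\GC^{j+1}_d)\lra0\]
	whose second map is induced by restricting concordances to $N\times1$.
	\item\label{enum:band-detect} There is an $n$, independent of $d$, such that $\pi_i\cX(V)\to\pi_iY_n(0)$ is injective on the $j$th band.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\CI$ for formal concordance immersions. There are fibre sequences
\[\overline{\CE}(O,N)\to\CE(O,N)\to\CI(O,N),\qquad\bEmb_\partial(O\times I,N\times I)\to\overline{\CE}(O,N)\to\bEmb_\partial(O,N),\]
natural in $O\subset N$. We apply $T_n\lambda$ to them and evaluate at $N$. The functor $\CI(-,N)$ is linear with $\CI(N,N)\simeq\Omega^{d+1}S^d$. So it gives a constant tower, whose only possible class in positive degrees lies in degree $d-2$. The functor $\bEmb_\partial(-,N)$ gives the tower $X_{d,n}$.

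Call the tower given by the remaining functor $Z_n$. The sets $U\times I$ for $U\in\cO_n(N)$ form a complete Weiss $n$-cover of $N\times I$, and have handles of index $1$. By \ref{enum:descent} and \ref{enum:convergence} there are compatible maps $Z_n\to X_{d+1,n}$, and $Z_\infty\approx X_{d+1}$.

The first claim and \ref{enum:band-1} now follow from \eqref{equ:ftw}, with loop order $j+1$ lying in the $j$th band. For \ref{enum:band-j}, the connecting map has the form $\oH_q(\GC_d^{j+1})\to\oH_q(\GC_{d+1}^{j+1})$. By \eqref{equ:range} there is no $q$ for which both groups are nonzero.

For \ref{enum:band-detect}, we claim that in a fibre sequence of towers $E'_n\to E_n\to E''_n$, if $E'$ satisfies \ref{enum:u-inj} and $E''$ satisfies \ref{enum:u-inj} and \ref{enum:u-ml}, then $E$ satisfies \ref{enum:u-inj}. Choose $n$ as in \ref{enum:u-inj} for $E'$ and $E''$, and then $n'$ as in \ref{enum:u-ml} for $E''$. Suppose that $x\in\pi_iE_\infty$ vanishes in $E_{n'}$. Then it vanishes in $E''_\infty$, so it comes from some $x'\in\pi_iE'_\infty$. In $E'_{n'}$ the class $x'$ is a boundary. So in $E'_n$ it agrees with the boundary of a class from $\pi_{i+1}E''_\infty$. By the choice of $n$, it equals that boundary already in $E'_\infty$. Thus $x=0$, which proves the claim.

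By Lemma~\ref{lem:uniform}, the tower $X_{d,n}$ satisfies both conditions, and $Z_n$ satisfies \ref{enum:u-inj} because it maps to $X_{d+1,n}$. Applying the claim to the two fibre sequences in turn gives \ref{enum:band-detect}.
\end{proof}

\subsection{Definition of the operator}\label{sec:kappa}
For even $r\ge4$, let $B=B_r$ be the $(r-1)$-connected cover of the fibre of
\[(p_1,\ldots,p_{r/2-1})\colon \mathrm{BSO}(r)\lra\textstyle\prod_{i<r/2}K(\bfZ,4i).\]
It has finite type and carries an oriented bundle $\xi$ of rank $r$. Its cohomology is $\oH^*(B)=\bfQ[e]$, where $e$ is the Euler class of $\xi$. For a local system $Z$ of rational spectra on $B$, the homotopy groups of the spectrum of sections $\Gamma(Z)$ form a $\bfQ[e]$-module. We regard \eqref{equ:square} as a square of local systems on $B$, by putting $W=\xi_b$.

For a given $d$, we write $Z^{[j]}$ for the truncation of $Z$ to the \emph{$j$th window}, by which we mean the degrees from $(j-\frac12)d$ to $(j+\frac12)d$. A collection $Z=(Z_d)$ of spectra or local systems, indexed by large $d$, is \emph{sparse} if for each $j\in\bfZ$ there is a $c$ such that, for large $d$, the homotopy of $Z_d$ in the $j$th window lies in degrees within $c$ of $jd$. On sparse collections the operation $(-)^{[j]}$ is exact for large $d$, as there are gaps at both ends of the window.

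Let $F$ be a functor of Euclidean spaces whose values $F(V)$ form a sparse collection, for instance the $c_0$-connected cover of $\cX$. Fix $j\ge1$, let $c$ be the constant for the $j$th window, and take $r>2c+2$. For large $d$, the local system $F(V\oplus\xi_b)^{[j]}$ has its homotopy in degrees within $c$ of $j(d+r)$. Since $B$ is $(r-1)$-connected, it is constant. So stabilisation gives a map
\[\sigma\colon\pi_iF(V)^{[j]}\lra\pi_i\Gamma\big(F(V\oplus\xi_b)^{[j]}\big)=\textstyle\bigoplus_{a\ge0}\pi_{i+ar}F(V\oplus\bfR^r)^{[j]}\cdot e^a.\]
If $|i-jd|\le c$, then only the summand $a=j$ can be nonzero.

\begin{dfn}
The \emph{Euler operator} is the map
\[\kappa\colon\pi_iF(V)^{[j]}\lra\pi_{i+jr}F(V\oplus\bfR^r)^{[j]}\]
defined by $\sigma(x)=\kappa(x)\cdot e^j$.
\end{dfn}

It is natural in $F$, and commutes with the connecting maps of fibre sequences of such functors.

\subsection{Localisation}\label{sec:localisation}
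Call a sparse collection $Z$ of local systems on $B$ \emph{torsion} if, for each $j$ and large $d$, a power of $e$ annihilates $\pi_*\Gamma(Z_d^{[j]})$. Call a map of collections \emph{good} if its source is sparse and its cofibre is torsion. Good maps are closed under retracts, extensions, and shifts by $ad+b$ for fixed integers $a$ and $b$. Moreover, a map is good if for each $\ell$ it agrees with a good map in degrees $\le\ell d$ for large $d$.

\begin{prop}\label{prop:localisation}
For finite $n$, the map $\iota\colon Y_n(0)\to Y_n(\xi_b)$ is good.
\end{prop}

\begin{proof}
We proceed in four steps. We write $W=\xi_b$, and all base points are fixed by $\OO(W)$.

\smallskip\noindent\emph{Step 1: wedges of spheres.} Let $A$ be a wedge of a fixed number of spheres of dimension $d+b$, for a fixed integer $b$. The map $\lambda(\Sigma A)\to\lambda(\Sigma A\wedge S^W)$ is the suspension of a map of free Lie algebras. Its part of bracket length $w$ is a retract of a finite sum of shifts, by $w(d+b)+1$, of the map $S^0\to S^{wW}$. On sections over $B$ this map is multiplication by $e^w$, so the sections of its cofibre are annihilated by $e^w$. The part of length $w$ lies in the $w$th window. So the map is good.

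\smallskip\noindent\emph{Step 2: configuration spaces.} The map $\lambda\Conf_s(N)\to\lambda\Conf_s(N\times D^W)$ of ordered configuration spaces is good. Indeed, by the Fadell--Neuwirth fibrations it is an iterated extension of maps as in Step 1, since the complement of finitely many points of $N$ in $N\times D^W$ is equivariantly a wedge of copies of $S^{d-1}\wedge S^W$. The same holds for $N\times I$ in place of $N$.

\smallskip\noindent\emph{Step 3: concordance embeddings of points.} Let $A\subset N$ be a set of $s$ interior points. We claim that $\lambda\CE(A,N)\to\lambda\CE(A,N\times D^W)$ is good. By Step 2 and the fibre sequence
\[\Emb_\partial(A\times I,N\times I)\lra\CE(A,N)\lra\Conf_s(N),\]
it suffices to treat the spaces of embeddings of arcs. Consider their embedding calculus towers. The $t$th approximation is at least $(t(d-2)-2)$-connected \cite{GW,GK}, so it suffices to treat each layer. On the first layer the map is a product of copies of $\Omega S^d\to\Omega(S^d\wedge S^W)$, which is covered by Step 1. By \ref{enum:layers}, the $t$th layer for $t\ge2$ is a finite product of $t$-fold loop spaces of total fibres of cubes of configuration spaces. This is covered by Step 2.

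\smallskip\noindent\emph{Step 4: the layers of $Y_n$.} Restricting a concordance embedding of a union of discs to their centres is an equivalence. So by \ref{enum:layers}, the $s$th layer of $Y_n(W)$ is a retract of the compactly supported sections of a local system on $\Conf_s(\mathrm{int}\,N)$, whose fibre is the total fibre of a cube of spectra as in Step 3. By Poincar\'e duality, this spectrum of sections is the colimit of the local system, shifted by $-sd$.

The space $\Conf_s(\mathrm{int}\,N)$ is simply connected, and its integral homology is free and lies in degrees $a(d-1)$ for $0\le a<s$. So it is equivalent to a complex whose cells lie in these dimensions, and the number of cells is independent of $d$. As $\OO(W)$ does not act on this space, the skeletal filtration is one by local systems on $B$. It exhibits the map on $s$th layers as a retract of an iterated extension of shifts of the maps of Step 3. Hence this map is good, and so is $\iota$.
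\end{proof}

\subsection{Bijectivity}
\begin{thm}\label{thm:bijective}
Fix $j\ge1$ and a sufficiently large even $r$. Then for all large $d$, the Euler operator
\[\kappa\colon\pi_*\cX(V)^{[j]}\lra\pi_{*+jr}\cX(V\oplus\bfR^r)^{[j]}\]
is an isomorphism.
\end{thm}

\begin{proof}
Choose $n$ as in Lemma~\ref{lem:bands}~\ref{enum:band-detect}. Restricting \eqref{equ:square} to the $j$th window and taking sections gives a commutative square
\[\begin{tikzcd}
	\pi_*\cX(V)^{[j]}\arrow[r]\arrow[d,"\sigma"']&\pi_*Y_n(0)^{[j]}\otimes\bfQ[e]\arrow[d,"\iota"]\\
	\pi_*\Gamma\big(\cX(V\oplus\xi_b)^{[j]}\big)\arrow[r,"\rho"]&\pi_*\Gamma\big(Y_n(\xi_b)^{[j]}\big).
\end{tikzcd}\]
The top map is injective by the choice of $n$. By Proposition~\ref{prop:localisation}, the kernel of the right map is annihilated by a power of $e$. Its source is a free $\bfQ[e]$-module, so it is injective. Hence $\sigma$ is injective, and so is $\kappa$.

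For $j\ge2$, the source and target of $\kappa$ have the same finite dimension, by Lemma~\ref{lem:bands}~\ref{enum:band-j} and because $r$ is even. For $j=1$, the dimension of the source depends only on $d$. It is bounded by Lemma~\ref{lem:bands}~\ref{enum:band-1}, and we have just seen that it does not decrease from $d$ to $d+r$. So it is the same for $d$ and $d+r$ once $d$ is large.
\end{proof}

\section{Theorem~\ref{bigthm:realisation}: realisation}\label{sec:realisation}
We prove a stronger statement, about concordances.

\begin{thm}\label{thm:concordance-realisation}
For $j\ge1$ and large $d$, the map $\pi_i(\oC(D^d))_\bfQ\to\pi_iT_\infty^\bfQ\oC(D^d)$ is surjective in the $j$th band.
\end{thm}

\begin{proof}
Choose $r$ as in Theorem~\ref{thm:bijective}. We prove the claim for the disc of dimension $d+r$ for all large $d$, using Section~\ref{sec:euler} with $m=d$ and $V=0$.

Give $B$ a CW structure of finite type with a single cell in dimensions below $r$, and let $K$ be its $jr$-skeleton. Choose $z\in\oH_{jr}(K)$ with $\langle e^j,z\rangle=1$. We may assume that $d>2\dim K$. Let $x\in\pi_i\cX(0)$ be a class in the $j$th band. We claim that
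\begin{equation}\label{equ:slant}
	\sigma_\xi(z\otimes x)=\inc(\kappa(x))\quad\text{in}\quad\pi_{i+jr}\colim_{b\in K}\cX(\xi_b).
\end{equation}
It suffices to check this after replacing $\cX(-)$ by its cover that starts at the bottom of the $j$th window. The higher bands begin near degree $(j+1)d$, so for large $d$ they do not affect the colimit in degree $i+jr$. We may therefore replace $\cX(-)$ by $\cX(-)^{[j]}$. The local system $\cX(\xi_b)^{[j]}$ is constant, so $\sigma_\xi(z\otimes x)$ is the cap product of $z$ with $\sigma(x)=\kappa(x)e^j$. This proves \eqref{equ:slant}.

Applying the natural map $\partial\colon\cX\to\Sigma\cS$ to \eqref{equ:slant} gives
\[\sigma_\xi(z\otimes\partial x)=\pm\,\inc(\partial\kappa(x)).\]
By Proposition~\ref{prop:twisting} with $M$ a point, $\partial\kappa(x)=0$. So $\kappa(x)$ lifts to the homotopy of $\cC(D^d,\bfR^r)\simeq\lambda\oC(D^{d+r})$. By Theorem~\ref{thm:bijective}, every class in the $j$th band of $\cX(\bfR^r)\approx T_\infty^\bfQ\oC(D^{d+r})$ has the form $\kappa(x)$.
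\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigthm:realisation}]
Set $j=k-1\ge2$. Restricting concordances to $D^d\times1$ gives, in the $j$th band, a commutative square
\[\begin{tikzcd}
	\pi_i(\oC(D^d))_\bfQ\arrow[r]\arrow[d]&\pi_iT_\infty^\bfQ\oC(D^d)\arrow[d]\\
	\pi_i(\Diff_\partial(D^d))_\bfQ\arrow[r]&\oH_{i+d+1}(\GC_d^k)
\end{tikzcd}\]
whose bottom map is \eqref{equ:invariant}. For large $d$, the top map is surjective by Theorem~\ref{thm:concordance-realisation}, and the right map is surjective by Lemma~\ref{lem:bands}~\ref{enum:band-j}. So the bottom map is surjective. Outside the $j$th band its target vanishes.
\end{proof}

\section{Theorem~\ref{bigthm:tower}: the orthogonal tower}\label{sec:tower}
Fix $m\ge3$, and let $F(V)$ be the $c_0$-connected cover of $\cX(D^m,V)$. As before, $d=m+\dim V$. By Lemma~\ref{lem:bands}, all the homotopy of $F(V)$ lies in the bands. We show that the Taylor tower of $F$ is the filtration by bands.

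\begin{lem}\label{lem:analytic}
For $j\ge0$ there is a $c$ such that $F^{(j+1)}(V)$ is $((j+1)d-c)$-connected for all large $d$.
\end{lem}

\begin{proof}
Set $G=F^{(j+1)}$. By \ref{enum:o-fibre}, $G$ is a finite iterated extension of desuspensions of the functors $F(-\oplus\bfR^a)$ for $0\le a\le j+1$. So its values are sparse, and for large $d$ they have no homotopy in or below the zeroth window. It remains to show that $G(V)^{[\ell]}$ vanishes for $1\le\ell\le j$ and large $d$.

Choose $r$ so large that $\kappa$ is defined on the $\ell$th window for all functors in this extension. By Theorem~\ref{thm:bijective} and the five lemma, $\kappa$ is bijective on $\pi_*G(V)^{[\ell]}$ for large $d$. On the other hand, by \ref{enum:o-euler} the map $G(V)\to G(V\oplus\xi_b)$ factors over $B$ through
\[S^0\wedge G(V)\lra S^{(j+1)\xi_b}\wedge G(V).\]
For large $d$ this factorisation restricts to the $\ell$th window. So for $x\in\pi_*G(V)^{[\ell]}$, the class $\sigma(x)=\kappa(x)e^\ell$ is divisible by $e^{j+1}$ in the free module $\pi_*G(V\oplus\bfR^r)^{[\ell]}\otimes\bfQ[e]$. As $\ell\le j$, this forces $\kappa(x)=0$, and hence $x=0$.
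\end{proof}

\begin{prop}\label{prop:layers}
For $j\ge1$ and large $d$, we have $\pi_*\cL_jF(V)\cong\pi_*F(V)^{[j]}$.
\end{prop}

\begin{proof}
We show by induction on $j\ge0$ that, for large $d$, the map $F(V)\to\cP_jF(V)$ is an isomorphism on the first $j$ bands and that its target has no other homotopy. For $j=0$ this holds since the connectivity of $F(V)$ tends to infinity, so that $\cP_0F=0$.

Let $j\ge1$. By Lemma~\ref{lem:analytic} and \ref{enum:o-conn}, the map $F(V)\to\cP_jF(V)$ is an isomorphism on homotopy groups in degrees below $(j+1)d-c$, for some constant $c$. Consider the fibre sequence
\[\cL_jF(V)\lra\cP_jF(V)\lra\cP_{j-1}F(V).\]
By induction, in degrees below $(j+1)d-c$ the homotopy of $\cL_jF(V)$ is exactly the $j$th band of $F(V)$.

It has no further homotopy. Indeed, by \eqref{equ:periodicity} a class in degree $jd+a$ gives a class in degree $jd'+a$ in every dimension $d'\ge d$ of the same parity. For large $d'$ this degree is below $(j+1)d'-c$, so it lies in the $j$th band, which means that $-3j-1\le a\le0$. This proves the proposition and the induction step.
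\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigthm:tower}]
Let $j\ge2$ and $m>8j$. By Theorem~\ref{bigthm:linearity} with $M$ a point, the functors $\cC(D^m,-)$ and $F$ have equivalent $j$th layers. Since $\cC(D^m,V)\simeq\lambda\cF(*,\bfR^m\oplus V)$ naturally in $V$, this means that
\[\big((S^{jd}\wedge\Theta^{(j)})_{h\OO(j)}\big)_\bfQ\simeq\cL_jF(V)\qquad\text{for }d=m+\dim V.\]
For large $d$, the claim now follows from Proposition~\ref{prop:layers} and Lemma~\ref{lem:bands}~\ref{enum:band-j}. Replacing $d$ by $d+2$ shifts both sides of the claimed isomorphism by $2j$ degrees, so it holds for all $d\ge0$.
\end{proof}

\begin{thebibliography}{BdBW18}
\bibitem[All78]{Allday} C.~Allday, \emph{On the rational homotopy of fixed point sets of torus actions}, Topology \textbf{17} (1978).
\bibitem[BdBW13]{BdBWSheaf} P.~Boavida de Brito and M.~Weiss, \emph{Manifold calculus and homotopy sheaves}, Homology Homotopy Appl. \textbf{15} (2013).
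\bibitem[BdBW18]{BdBWConf} P.~Boavida de Brito and M.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. \textbf{11} (2018).
\bibitem[BoW26]{BW} B.~Botvinnik and T.~Watanabe, \emph{Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.
\bibitem[BrW24]{BrunWillwacher} S.~Brun and T.~Willwacher, \emph{Graph homology computations}, New York J. Math. \textbf{30} (2024).
\bibitem[Cer70]{Cerf} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970).
\bibitem[DT22]{DT} J.~Ducoulombier and V.~Turchin, \emph{Delooping the functor calculus tower}, Proc. Lond. Math. Soc. \textbf{124} (2022).
\bibitem[EG98]{EG} Y.~Eliashberg and M.~Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser.~2 \textbf{186} (1998).
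\bibitem[FTW17]{FTW} B.~Fresse, V.~Turchin, and T.~Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.
\bibitem[FW20]{FW} B.~Fresse and T.~Willwacher, \emph{The intrinsic formality of $E_n$-operads}, J. Eur. Math. Soc. \textbf{22} (2020).
\bibitem[Goo90]{Goodwillie} T.~Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem. Amer. Math. Soc. \textbf{86} (1990).
\bibitem[GK15]{GK} T.~Goodwillie and J.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).
\bibitem[GW99]{GW} T.~Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. \textbf{3} (1999).
\bibitem[KW17]{KW} A.~Khoroshkin and T.~Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.
\bibitem[Kon94]{Kontsevich} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.
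\bibitem[KK22]{KK} M.~Krannich and A.~Kupers, \emph{The Disc-structure space}, arXiv:2205.01755.
\bibitem[KrRW21]{KrRW} M.~Krannich and O.~Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $\BTop(-)$}, arXiv:2109.03500.
\bibitem[KuRW20]{KuRW} A.~Kupers and O.~Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, arXiv:2007.13884.
\bibitem[RW22]{RW} O.~Randal-Williams, \emph{Diffeomorphisms of discs}, Proceedings of the ICM 2022, arXiv:2201.02380.
\bibitem[Wat09]{WatanabeII} T.~Watanabe, \emph{On Kontsevich's characteristic classes for higher-dimensional sphere bundles II: higher classes}, J. Topol. \textbf{2} (2009).
\bibitem[Wat18]{WatanabeEven} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448, and its addendum.
\bibitem[Wei95]{WeissOrthogonal} M.~Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. \textbf{347} (1995); erratum, \textbf{350} (1998).
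\bibitem[Wei99]{WeissImmersion} M.~Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. \textbf{3} (1999).
\bibitem[Wil15]{Willwacher} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. \textbf{200} (2015).
\end{thebibliography}

\end{document}
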